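\documentclass[11pt,oneside]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{conjecture}{Conjecture}
\theoremstyle{definition}
\newtheorem*{remark}{Remark}
\newtheorem*{definition}{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\G}{\Gamma}
\newcommand{\Ga}{\Gamma_{\mathrm a}}
\newcommand{\Gb}{\Gamma_{\mathrm b}}
\newcommand{\db}{\delta_{\mathrm b}}
\newcommand{\e}{\epsilon}
\newcommand{\ba}{\backslash}
\newcommand{\W}{\mathcal{W}}
\newcommand{\SO}{\operatorname{SO}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\li}{\operatorname{li}}
\newcommand{\ess}{\sigma_{\mathrm{ess}}}

\title[Failure of square-root cancellation]{Failure of square-root cancellation on convex cocompact hyperbolic manifolds}
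\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The Jakobson--Naud conjecture predicts that a convex cocompact hyperbolic manifold with critical exponent $\delta$ has only finitely many resonances with $\Re s>\delta/2+\e$. We give Zariski dense counterexamples in every dimension $n\ge 6$. On these manifolds neither the prime geodesic theorem nor the decay of matrix coefficients has a square-root error term, even after finitely many secondary terms are removed. In high dimensions we obtain infinitely many resonances with $\Re s>\delta-\frac12-\e$, with $\delta$ arbitrarily large. For surfaces, where the conjecture remains open, we show that $\delta/2$ cannot be replaced by a smaller continuous function of $\delta$.
\end{abstract}

\maketitle

\section{Introduction}

Let $G=\SO(n,1)_+$ and let $\G<G$ be convex cocompact. For us this term includes that $\G$ is torsion free, non-elementary, and not a lattice. Let $\delta=\delta(\G)$ be the critical exponent and put $X=\G\ba\HH^n$. Consider two asymptotic problems.
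\begin{enumerate}
\item Count the set $\mathcal G(T)$ of oriented primitive closed geodesics on $X$ of length at most $T$.
\item Describe the matrix coefficients $m_{\phi,\psi}(t)=\int_{\G\ba G}\phi(ga_t)\psi(g)\,dg$, where $a_t$ is the frame flow and $\phi,\psi\in C_c^\infty(\G\ba G)$.
\end{enumerate}
For Zariski dense $\G$ both have been solved with a power saving:
\begin{gather*}
\#\mathcal G(T)=\li(e^{\delta T})+O(e^{(\delta-\eta)T}),\\
e^{(n-1)t}m_{\phi,\psi}(t)=C(\phi,\psi)e^{\delta t}+O(e^{(\delta-\eta)t}).
\end{gather*}
The estimates for the geodesic flow come from work of Dolgopyat, Naud and Stoyanov \cite{Do,Na1,St}. Winter \cite{Wi} reached general $\phi,\psi$ by proving exponential mixing of the frame flow; see also \cite{SW}. These arguments leave open how large the errors really are.

That question is governed by the \emph{resonances} of $X$, the poles of the meromorphic continuation of the resolvent $(\Delta-s(n-1-s))^{-1}$ of the positive Laplacian \cite{MM,GZ}. A resonance $s$ contributes a term of size $e^{\Re(s)T}$. Finitely many such terms can be moved into the main term, so the quantity that matters is
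\[
\ess(\G)=\inf\{\sigma:\ X \text{ has finitely many resonances with }\Re s\ge\sigma\}.
\]
For a closed manifold all but finitely many poles lie on $\Re s=(n-1)/2=\delta/2$. It has been expected that this form of square-root cancellation survives in infinite volume.

\begin{conjecture}[Jakobson--Naud]
Every convex cocompact $\G$ satisfies $\ess(\G)\le\delta/2$.
\end{conjecture}

Jakobson and Naud \cite{JN} made the conjecture for surfaces, where they predicted equality. The version in all dimensions is stated in \cite[\S1]{Dy}. Our main result is that this version is false.

\begin{theorem}\label{main1}
For every $n\ge6$ and $\e>0$ there is a Zariski dense convex cocompact subgroup $\G<\SO(n,1)_+$ with
\[
2\le\delta(\G)<2+\e\qquad\text{and}\qquad \ess(\G)>\tfrac{13}{12}-\e .
\]
\end{theorem}

The conjecture cannot be repaired by changing the constant: no bound $\ess\le c\,\delta$ with $c<1$ holds in all dimensions.

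\begin{theorem}\label{main2}
For all integers $p\ge3$ and $n\ge 6p+2$, and every $\e>0$, there is a Zariski dense convex cocompact subgroup $\G<\SO(n,1)_+$ with
\[
p-1\le\delta(\G)<p-1+\e\qquad\text{and}\qquad \ess(\G)>\delta(\G)-\tfrac12-\e .
\]
\end{theorem}

For small $\e$ the groups in both theorems satisfy the hypothesis of the next statement, which returns to our two problems. We read $\li(e^{sT})$ as $\int_1^Te^{su}\,du/u$.

\begin{corollary}\label{coro}
Suppose that $\max(\delta/2,\delta-1)<\sigma<\ess(\G)$, and let $F\subset\C$ be finite.
\begin{enumerate}
\item There are no constants $c_s$ for which
\[
\#\mathcal G(T)=\sum_{s\in F}c_s\li(e^{sT})+O(e^{\sigma T}).
\]
\item For some $\phi,\psi\in C_c^\infty(X)$ there are no polynomials $P_s$ for which
\[
e^{(n-1)t}m_{\phi,\psi}(t)=\sum_{s\in F}P_s(t)e^{st}+O(e^{\sigma t}).
\]
\end{enumerate}
\end{corollary}

The method also applies to surfaces. There Jakobson and Naud proved $\ess\ge\delta/2-\delta^2$ for $\delta\le1/2$, and $\ess\ge\delta/2-1/4$ for subgroups of arithmetic groups with $\delta>1/2$. We find examples that come arbitrarily close to their predicted lower bound, throughout the range of $\delta$.

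\begin{theorem}\label{main3}
For every $\delta_0\in(0,1)$ and $\e>0$ there is a convex cocompact $\G<\SO(2,1)_+$ with $\delta_0\le\delta(\G)<\delta_0+\e$ and $\ess(\G)>\delta(\G)/2-\e$.
\end{theorem}

\begin{remark}
We do not decide the conjecture in dimensions $2$ to $5$. Our examples are Baire generic members of explicit finite dimensional families, and the proof does not single out one member.
\end{remark}

\subsection{Sketch of proof}
The conjecture rests on the idea that the phases $e^{-it\ell}$ attached to long closed geodesics behave independently. We make exponentially many of them agree.

An arithmetic lattice in $\SO(p,1)$ has about $N^{p-1}$ elements with $\cosh d(o,go)\le N$, but these realize only $O(N)$ distances. For $p\ge3$ the distances therefore have large multiplicity. Ordinarily this is lost when $g$ is used as a letter in a long word, because the length of the word also depends on the angles that $g$ makes with its neighbours. We remove that dependence by letting the neighbours act on orthogonal subspaces, so that all the angles are right angles. Up to a very small error, the length of the word then depends on $g$ only through $d(o,go)$. Section \ref{sec4} builds the groups and Section \ref{sec5} proves this estimate. In Theorem \ref{main1}, three dimensions carry the lattice and three more carry the neighbours.

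The special words form a very small part of the group, and the remaining words could cancel their contribution. To exclude this we deform the group, keeping the right angles, and take a Fourier transform in the deformation parameters. This sorts the closed geodesics by the gradients of their lengths. In Section \ref{sec6} we show that any geodesic with almost the same gradient as a special word also has almost the same length. So there is no cancellation at the frequencies of the special words. Section \ref{sec3} turns this into a lower bound for $\ess$ by the theorems of Plancherel and Baire.

\subsection{Remarks on earlier ideas}
Deducing the existence of resonances from a mean square of sums over closed geodesics is the method of \cite{JN}, where arithmetic multiplicities are also used. Naud \cite{Na3} averaged over a family of systems to bound the rate of mixing of circle extensions from below. The effect of repeated distances on the hyperbolic lattice point problem appears in Phillips--Rudnick \cite{PR}. Orthogonality is a known obstruction to fractal uncertainty principles \cite{BLT,Co}. Our groups are instances of the Klein--Maskit combination procedure. The new points are the use of orthogonality to preserve multiplicities in long words, and the isolation of those words by their gradients.

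\section{Notation and background}

\subsection{The linear model}
Let $\R^{n,1}$ have basis $e_0,\dots,e_n$ and form $\langle x,y\rangle=-x_0y_0+\sum_{i\ge1}x_iy_i$. Norms of vectors and matrices are Euclidean. We take $o=e_0$ and write
\[
c(g)=-\langle ge_0,e_0\rangle=\cosh d(o,go).
\]
Put $e_\pm=e_0\pm e_1$. The element $a_t=\exp(tH)$ multiplies $e_\pm$ by $e^{\pm t}$ and fixes $e_2,\dots,e_n$. The Cartan decomposition gives
\begin{equation}\label{cartan}
\|g\|\asymp\|\wedge^2g\|\asymp c(g),
\end{equation}
and shows that $g$ acts on the boundary sphere with Lipschitz constant $O(c(g))$. A loxodromic element of translation length $\ell$ has simple eigenvalues $e^{\pm\ell}$, with null eigenvectors, and its other eigenvalues have modulus one.

A vector in the closed forward light cone is \emph{normalized} if it has the form $e_0+x$ with $x\in\R^n$. The points $x$ fill the closed unit ball. This is the Klein model of $\HH^n\cup\partial\HH^n$, in which geodesics and half-spaces are Euclidean.

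\subsection{Convex cocompact groups}
We use the following standard facts. A homomorphism to $G$ from a finitely generated torsion free group is injective, with discrete image and compact convex core, if its orbit map is a quasi-isometric embedding. A non-elementary discrete group is Zariski dense if its limit set spans $\R^{n,1}$. For a convex cocompact group or a cocompact lattice,
\begin{equation}\label{count}
\#\{g\in\G:c(g)\le N\}\asymp N^{\delta}
\end{equation}
by \cite{Su}, and $\sum_we^{-s\ell_w}$ converges for $s>\delta$. Here and below $w$ runs over the non-trivial conjugacy classes, and $\ell_w$ is the length of the corresponding closed geodesic. We write $\ell_w^*$ for its primitive length.

Every number in $(0,1)$ is the critical exponent of a convex cocompact Fuchsian group. In $\SO(3,1)_+$ there are convex cocompact groups with exponent arbitrarily close to $2$: by \cite{BJ}, the exponents of quasi-Fuchsian groups tend to $2$ when the groups converge algebraically to a geometrically infinite one.

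\subsection{A lattice with few distances}
\begin{lemma}\label{arith}
For each $p\ge2$ there is a torsion free cocompact lattice $\Ga<\SO(p,1)_+$ on which distinct values of $c$ differ by at least $1/2$.
\end{lemma}

\begin{proof}
The matrices over $\Z[\sqrt2]$ that preserve $-\sqrt2x_0^2+x_1^2+\dots+x_p^2$ form a cocompact lattice in the orthogonal group of this form. Let $\Ga$ be a torsion free subgroup of finite index lying in the identity component. Rescaling $x_0$ does not change diagonal entries, so $c(g)=g_{00}\in\Z[\sqrt2]$. The Galois conjugate of $g$ preserves a definite diagonal form, so the conjugate of $g_{00}$ has modulus at most $1$. A non-zero difference of two values of $c$ thus has a conjugate of modulus at most $2$, while its norm is a non-zero integer.
\end{proof}

\subsection{The Selberg zeta function}
For $\Re s>\delta$ define
\[
Z(s)=\exp\Big(-\sum_w\frac{\ell_w^*}{\ell_w}\,\frac{e^{-s\ell_w}}{\det(I-e^{-\ell_w}\mathrm{hol}_w)}\Big),
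\]
where $\mathrm{hol}_w\in\SO(n-1)$ is the holonomy. The following is our main input from scattering theory.

\begin{theorem}[Patterson--Perry \cite{PP}; see also Bunke--Olbrich \cite{BO}]\label{zeta}
For convex cocompact $\G<\SO(n,1)_+$, the function $Z$ extends to $\C$ as a quotient of entire functions of order at most $n$. Off the real axis it has no poles, and its zeros there are exactly the non-real resonances.
\end{theorem}

Put $D(s)=\sum_w\ell_w^*e^{-s\ell_w}$. The determinant above is $1+O(e^{-\ell_w})$, so
\begin{equation}\label{DZ}
Z'/Z-D\ \text{ is an absolutely convergent Dirichlet series on }\Re s>\delta-1.
\end{equation}

\subsection{Previous work on the essential gap}
Dolgopyat's method gives $\ess<\delta$ \cite{Na1,St}. Further upper bounds come from the fractal uncertainty principle of Dyatlov--Zahl \cite{DZa}. Bourgain--Dyatlov \cite{BD} used it to prove $\ess<1/2$ for all convex cocompact surfaces, and Cohen--Dyatlov \cite{CD} recently gave explicit gaps for $\delta$ near $1/2$. Higher dimensional uncertainty principles are proved in \cite{BLT,Co}. Evidence for the conjecture includes the density theorems of Naud \cite{Na2} and Dyatlov \cite{Dy}, which improve the fractal Weyl bound to the right of $\delta/2$. It also includes the theorem that random covers of a Schottky surface have, with high probability, no new resonances in a fixed compact subset of $\{\Re s>\delta/2\}$ \cite{CMN}.

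\section{Families of groups and sums over closed geodesics}\label{sec3}

In this section we reduce the theorems to a statement about lengths. Define
\[
S(t,T)=\sum_w\ell_w^*\,e^{-(\ell_w-T)^2/2}\,e^{-it\ell_w},\qquad
\bar\sigma(\G)=\max\big(\ess(\G),\,\delta(\G)-1,\,0\big).
\]

\begin{lemma}\label{upper}
If $\sigma>\bar\sigma(\G)$, there is $C$ such that
\begin{equation}\label{Sbound}
|S(t,T)|\le C\,t^{n+1}e^{\sigma T}\qquad\text{whenever }1\le T\le t.
\end{equation}
\end{lemma}

\begin{proof}
We may assume that $\sigma<n$ and that $t$ is large. For $t_0$ large, the region $\sigma\le\Re s\le n$, $\Im s\ge t_0$ lies at a positive distance from the zeros and poles of $Z$. By Hadamard factorization and \eqref{DZ}, $D$ is holomorphic and $O(|s|^{n+1})$ there. We have
\[
S(t,T)=\frac1{i\sqrt{2\pi}}\int_{\Re z=n}D(z+it)\,e^{z^2/2+zT}\,dz .
\]
Move the part of the contour with $|\Im z|\le t/2$ to $\Re z=\sigma$. It then contributes $O(t^{n+1}e^{\sigma T})$. The two horizontal segments and the two tails contribute $O(t^{n+1}e^{nT-t^2/8})=O(1)$.
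\end{proof}

\begin{definition}
A \emph{regular family} consists of a group $\G$, an open set $U\subset\R^\nu$, and injective homomorphisms $\rho_\theta:\G\to G$ for $\theta\in U$, with convex cocompact images $\G_\theta$. We require the lengths $\ell_w(\theta)$ to be smooth and to satisfy $|\partial^I\ell_w|\le C_I\ell_w$ on $U$ for each multi-index $I$, with $C_I$ independent of $w$.
\end{definition}

\begin{proposition}\label{criterion}
Consider a regular family and numbers $J,\lambda>0$. Suppose that for each $\theta_0\in U$ and each large $N$ there is a set $\W$ of conjugacy classes with the following properties. Lengths and gradients are evaluated at $\theta_0$, and implied constants do not depend on $N$.
\begin{enumerate}
\item[(a)] $\ell_w=J\log N+O(1)$ for $w\in\W$.
\item[(b)] If $w\in\W$, and $w'$ is any non-trivial class with $|\nabla\ell_w-\nabla\ell_{w'}|\le N^{-2.1}$, then $\ell_w-\ell_{w'}=O(N^{-5})$.
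\item[(c)] The gradients $\nabla\ell_w$, $w\in\W$, lie in $M$ balls of radius $O(N^{-5})$, where $\#\W/\sqrt M\gg N^\lambda$.
\end{enumerate}
Then $\bar\sigma(\G_\theta)\ge(\lambda-5(n+1))/J$ for all $\theta$ outside a meagre subset of $U$.
\end{proposition}

\begin{proof}
Write $S_\theta$ for the sum attached to $\G_\theta$. Fix $\theta_0$ and put
\[
T=J\log N,\qquad t=N^{4.8},\qquad r=N^{-2.5}.
\]

\noindent\textbf{Claim:} $\sup_{|\theta-\theta_0|\le r}|S_\theta(t,T)|\gg N^\lambda$.

\smallskip
We use the convention $\hat f(\xi)=\int f(\zeta)e^{i\xi\cdot\zeta}d\zeta$. Fix $\kappa>\nu+10nJ$. There is a bounded function $\chi$, supported in the unit ball of $\R^\nu$, whose transform is positive and satisfies
\[
\hat\chi(\xi)\asymp(1+|\xi|)^{-\kappa}.
\]
Indeed, take $\hat\chi=|\hat\varphi|^2*(1+|\cdot|)^{-\kappa}$ with $\varphi\ne0$ smooth and supported in the ball of radius $1/2$. Let
\[
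f(\zeta)=\chi(\zeta)\,S_{\theta_0+r\zeta}(t,T).
\]

In the rest of the proof of the claim, $\ell_w$ means $\ell_w(\theta_0)$. Since $\ell_w(\theta_0+r\zeta)=(1+O(r))\ell_w$, the classes with $\ell_w>2T$ contribute $o(1)$ to $f$, uniformly. For the other classes put
\[
A_w=\ell_w^*e^{-(\ell_w-T)^2/2},\qquad \eta_w=tr\,\nabla\ell_w(\theta_0).
\]
The term of $S_{\theta_0+r\zeta}(t,T)$ indexed by $w$ is
\[
A_w\,e^{-it\ell_w}\,e^{-i\eta_w\cdot\zeta}\,(1+E_w(\zeta)).
\]
By Taylor's formula and regularity, $E_w$ and each of its derivatives is $O(rT^2+tr^2T)=O(N^{-0.1})$ on $|\zeta|\le2$. Multiply $E_w$ by a fixed smooth cutoff equal to $1$ on the unit ball. Its transform is then $O(N^{-0.1}(1+|\xi|)^{-\kappa-\nu-1})$, and convolving with $\hat\chi$ gives $|\widehat{\chi E_w}|\ll N^{-0.1}\hat\chi$. Therefore
\begin{equation}\label{fhat}
\hat f(\xi)=\sum_{\ell_w\le2T}A_w\,e^{-it\ell_w}\,\hat\chi(\xi-\eta_w)\,\big(1+O(N^{-0.1})\big)+o(1).
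\end{equation}

Let $\Omega$ be the union of the unit balls about the points $\eta_w$, $w\in\W$. Take $\xi\in\Omega$, say $|\xi-\eta_{w_0}|\le1$ with $w_0\in\W$. The terms of \eqref{fhat} with $|\eta_w-\eta_{w_0}|>N^{0.2}$ sum to $O(e^{2nT}N^{-0.2\kappa})=o(1)$. Because $tr=N^{2.3}$, hypothesis (b) applies to all the other terms, and gives $t(\ell_w-\ell_{w_0})=O(N^{-0.2})$. Their arguments thus agree up to $o(1)$. By (a) we have $A_w\gg1$ on $\W$, so
\[
|\hat f(\xi)|\gg\#\{w\in\W:|\xi-\eta_w|\le1\}\qquad(\xi\in\Omega).
\]
By (c) the volume of $\Omega$ is $O(M)$. Integrating, and using Cauchy--Schwarz and Plancherel,
\[
\#\W\ll\int_\Omega|\hat f|\ll\sqrt M\,\|f\|_{L^2}\ll\sqrt M\sup_{|\theta-\theta_0|\le r}|S_\theta(t,T)|.
\]
This proves the claim.

Now let $\sigma<(\lambda-5(n+1))/J$ be rational and let $C$ be a positive integer. Let $F_{\sigma,C}$ be the set of $\theta\in U$ for which $S_\theta$ satisfies \eqref{Sbound}. Regularity makes $S_\theta(t,T)$ continuous in $\theta$, so $F_{\sigma,C}$ is closed in $U$. If $\theta_0$ were an interior point, the claim would give $N^\lambda\ll N^{4.8(n+1)+\sigma J}$ for all large $N$, which is false. So each $F_{\sigma,C}$ is nowhere dense. By Lemma \ref{upper}, these countably many sets contain every $\theta$ for which the conclusion fails.
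\end{proof}

The loss $5(n+1)/J$ is the reason for using words with many letters. We need $J$ to be large while the dimension stays fixed.

\section{Necklace groups}\label{sec4}

\subsection{The construction}
Fix integers $p,q\ge2$ and $0\le k\le6$, and let $n=q+kp$. Split the coordinates as
\[
\R^{n,1}=E\oplus V_1\oplus\dots\oplus V_k,\qquad E=\operatorname{span}(e_0,\dots,e_q),\quad\dim V_j=p.
\]
Let $\Pi$ and $\Pi_j$ be the projections to $E$ and $V_j$. An isometry of a coordinate subspace is always extended by the identity on the orthogonal complement. Put
\[
\alpha=e_0-e_1,\qquad\beta=e_0+e_2 .
\]
Let $\Ga$ be the lattice of Lemma \ref{arith}. Let $\Gb<\SO(E)_+$ be any convex cocompact group, with critical exponent $\db$. After conjugating $\Gb$, we may assume that the boundary points $\alpha,\beta$ lie in its domain of discontinuity, in different orbits.

Let $J\ge6(q+1)$ be a multiple of $6$. Take the cycle graph with vertex set $\Z/J\Z$, in which edge $i$ runs from vertex $i-1$ to vertex $i$. Attach a group $\G_i<G$ to each vertex as follows.
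\begin{itemize}
\item If $i\equiv j\pmod 6$ with $1\le j\le k$, then $\G_i$ is $\Ga$ acting on $\R e_0\oplus V_j$. We call $i$ an \emph{arithmetic vertex of type $j$}.
\item Otherwise $\G_i=\Gb$, and we call $i$ a \emph{base vertex}.
\end{itemize}
Let $\delta_*=\max_i\delta(\G_i)$. Let $\G\cong\G_1*\dots*\G_J*\Z$ be the fundamental group, based at $0$, of this graph of groups with trivial edge groups. Each element has a unique expression as a \emph{reduced word}
\[
g_0f_1g_1\cdots f_mg_m .
\]
Here $f_1,\dots,f_m$ is a closed path of oriented edges, each $g_l$ lies in the group of the vertex being visited, and $g_l\ne1$ if the path turns back there. A non-trivial conjugacy class either meets a vertex group, or is represented by a cyclically reduced word $f_1g_1\cdots f_mg_m$, which is unique up to cyclic permutation. Write $m_i(w)$ for the number of times this word crosses edge $i$, in either direction. In the first case put $m_i(w)=0$.

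Let $R$ be the rotation of the $(e_1,e_2)$-plane with $Re_1=e_2$ and $Re_2=-e_1$. For a large number $\tau$ and for $\theta=(\theta_i)\in\mathfrak{so}(E)^J$ put
\[
h_i=R\,a_\tau\exp(\theta_i)\,a_\tau\in\SO(E)_+ .
\]
Define $\rho_\theta:\G\to G$ by substituting $h_i$ for edge $i$, and $h_i^{-1}$ for its reverse. We often use the same symbol for a word and its matrix. A conjugacy class is \emph{round} if it has the form
\[
w=h_1g_1h_2g_2\cdots h_Jg_J,\qquad g_i\in\G_i,
\]
where $g_i=1$ is allowed. Different tuples $(g_i)$ give different classes.

It remains to choose the parameter set. Let $\omega(x)=-\frac12\langle x,e_-\rangle$. Then $\omega(e_+)=1$, and
\begin{equation}\label{rankone}
e^{-\tau}a_\tau x=\omega(x)e_++O(e^{-\tau}|x|).
\end{equation}
Give $\mathfrak{so}(E)$ a Euclidean norm with $|H|=1$. Choose $\e_0>0$ so that the following hold for complex $Y$ with $|Y|<2\e_0$: the map $\exp$ is a local diffeomorphism, $\|e^{\pm Y}-I\|\le1/10$, and the derivative of $\log\omega(e^Ye_+)$ in the direction $H$ is within $1/2$ of $1$. Let $U_\C$ be the set of complex $\theta$ with all $|\theta_i|<2\e_0$. Let $U$ be the set of real $\theta$ with all $|\theta_i|<\e_0$.

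\subsection{Products of nearly rank one matrices}
Until the end of this section, implied constants do not depend on $J$, $\tau$, $\theta$ or the word.

\begin{lemma}\label{transverse}
Let $g\in\G_i$ and $\xi,\xi'\in\{\alpha,\beta\}$. Then $-\langle g\xi,e_0\rangle\asymp c(g)$. Also $-\langle g\xi,\xi'\rangle\asymp c(g)$, unless $g=1$ and $\xi=\xi'$.
\end{lemma}

\begin{proof}
The points $\alpha,\beta$ lie in the domain of discontinuity of $\G_i$, in different orbits. For a base vertex this was arranged above. For an arithmetic vertex the limit set is the unit sphere of $V_j$, and $\langle g\beta,\alpha\rangle=-c(g)\ne0$. Since $\G_i$ is torsion free, both points have trivial stabilizer.

It follows that in the Klein model $g^{-1}o$ stays away from $\xi$. This gives the first estimate, because $\langle g\xi,e_0\rangle=\langle\xi,g^{-1}e_0\rangle$. Likewise the boundary point $g\xi$ stays away from $\xi'$ outside the excluded case. The ratio $\langle g\xi,\xi'\rangle/\langle g\xi,e_0\rangle$ is half the square of their Euclidean distance, which gives the second estimate.
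\end{proof}

\begin{lemma}\label{products}
The following hold for all large $\tau$.
\begin{enumerate}
\item For $\theta\in U$ and a reduced word $\gamma=g_0f_1\cdots f_mg_m$,
\[
\log c(\gamma)=2\tau m+\sum_{l=0}^m\log c(g_l)+O(m).
\]
\item Let $w=f_1g_1\cdots f_mg_m$ be cyclically reduced. Its translation length $\ell_w$ extends holomorphically to $U_\C$, and $e^{\ell_w}$ is an eigenvalue of $w$ there. Moreover
\begin{equation}\label{length}
\ell_w(\theta)=2\tau m+\sum_{l=1}^m\log b_l+\sum_im_i(w)\log\omega(e^{\theta_i}e_+)+O(me^{-\tau})
\end{equation}
on $U_\C$, where the numbers $b_l\asymp c(g_l)$ do not depend on $\theta$.
\item For $\theta\in U$, the normalized attracting null vector of this word is $\beta+O(e^{-\tau})$ if $f_1$ is some $h_i$. It is $\alpha+O(e^{-\tau})$ if $f_1$ is some $h_i^{-1}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Since $R^2a_\tau R^2=a_{-\tau}$, every edge letter can be written as $f=R_f\,a_\tau u_fa_\tau\,R_f'$, where
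\[
(R_f,u_f,R'_f)=
\begin{cases}
(R,\ e^{\theta_i},\ I)&\text{if }f=h_i,\\
(R^2,\ R^2e^{-\theta_i}R^2,\ R)&\text{if }f=h_i^{-1}.
\end{cases}
\]
In both cases $\omega(u_fe_+)=\omega(e^{\theta_i}e_+)$. The pair $(R_fe_+,(R_f')^{-1}e_-)$ equals $(\beta,\alpha)$ in the first case and $(\alpha,\beta)$ in the second.

For a vertex letter $g_l$ between $f_l$ and $f_{l+1}$ put
\[
L_l=a_\tau R'_{f_l}\,g_l\,R_{f_{l+1}}a_\tau\,u_{f_{l+1}},\qquad
b_l=\omega(R'_{f_l}\,g_l\,R_{f_{l+1}}e_+).
\]
Then $b_l=-\frac12\langle g_l\xi,\xi'\rangle$ with $\xi,\xi'\in\{\alpha,\beta\}$, and $\xi=\xi'$ only when the path turns back. So $b_l\asymp c(g_l)\asymp\|g_l\|$ by Lemma \ref{transverse}. Now \eqref{rankone} gives
\[
L_lx=e^{2\tau}b_l\big(\omega(u_{f_{l+1}}x)\,e_++O(e^{-\tau}|x|)\big),
\]
and the error is linear in $x$. Let $\mathcal B=\{x\in\C^{n+1}:\omega(x)=1,\ |x-e_+|\le1\}$. On $\mathcal B$ we have $|\omega(u_fx)-1|\le1/5$. Hence, for $x\in\mathcal B$,
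\begin{equation}\label{step}
L_lx=e^{2\tau}b_l\big(\omega(u_{f_{l+1}}x)+O(e^{-\tau})\big)\,\Phi_l(x),
\end{equation}
where $\Phi_l:\mathcal B\to\mathcal B$ has Lipschitz constant $O(e^{-\tau})$ and image within $O(e^{-\tau})$ of $e_+$.

For (1) we may assume $m\ge1$, and write
\[
\gamma e_0=g_0R_{f_1}a_\tau u_{f_1}\,L_1\cdots L_{m-1}\,a_\tau R'_{f_m}g_me_0 .
\]
By \eqref{rankone} and Lemma \ref{transverse}, the vector $a_\tau R'_{f_m}g_me_0$ is a point of $\mathcal B$ times a scalar $\asymp e^\tau c(g_m)$. For the same reasons, $-\langle g_0R_{f_1}a_\tau u_{f_1}x,e_0\rangle\asymp e^\tau c(g_0)$ for real $x\in\mathcal B$. Applying \eqref{step} to the factors in between proves (1).

For (2), read the indices cyclically. Then $w=QL_1\cdots L_mQ^{-1}$ with $Q=R_{f_1}a_\tau u_{f_1}$. The contraction $\Phi_1\circ\dots\circ\Phi_m$ has a unique fixed point $x\in\mathcal B$. This point is a uniform limit of iterates, so it is holomorphic in $\theta$, and it is real when $\theta$ is real. It is an eigenvector of $L_1\cdots L_m$. The eigenvalue is the product of the scalars in \eqref{step}, each evaluated within $O(e^{-\tau})$ of $e_+$. The sum of their principal logarithms is holomorphic and satisfies \eqref{length}. For real $\theta$ the eigenvalue is real and greater than $1$, so this sum is the translation length.

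Finally, the attracting vector of $w$ is $Qx$. By \eqref{rankone} its normalization is $R_{f_1}e_++O(e^{-\tau})$, which is (3).
\end{proof}

\subsection{First properties of the family}

\begin{proposition}\label{family}
Let $\e>0$. For large $\tau$, the representations $\rho_\theta$, $\theta\in U$, form a regular family with $\delta_*\le\delta(\G_\theta)\le\delta_*+\e$. If $k\ge1$, then $\G_\theta$ is Zariski dense for $\theta$ in an open dense subset of $U$.
\end{proposition}

\begin{proof}
For large $\tau$, Lemma \ref{products}(1) gives $\log c(\gamma)\ge\tau m+\sum\log c(g_l)$. The orbit maps of the vertex groups are quasi-isometric embeddings, so the same is true of $\G$. A non-trivial free product is not a cocompact lattice. Thus $\rho_\theta$ is injective and $\G_\theta$ is convex cocompact.

Let $s=\delta_*+\e$ and $\Sigma=\max_i\sum_{g\in\G_i}c(g)^{-s}$, which is finite. Then
\[
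\sum_{\gamma\in\G_\theta}c(\gamma)^{-s}\le\sum_{m\ge0}2^me^{-s\tau m}\,\Sigma^{m+1},
\]
and this converges for large $\tau$. The lower bound on $\delta(\G_\theta)$ holds because $\G_\theta$ contains a conjugate of each $\G_i$.

By \eqref{length} and Cauchy's estimates, each derivative of $\ell_w$ of positive order is $O(m)$ on $U$, while $\ell_w\ge m$. For a class that meets a vertex group, $\ell_w$ is constant. So the family is regular.

For an arithmetic vertex $i\in\{1,\dots,J\}$ of type $j$, the group $\G_\theta$ contains the conjugate of $\G_i$ by $h_1\cdots h_i$. Its limit set spans $\R o_i\oplus V_j$, where $o_i=h_1\cdots h_ie_0$. Varying $\theta_i$ moves $o_i$ through an open subset of $\HH^q$ and fixes the earlier points. If $k\ge1$ there are at least $q+1$ arithmetic vertices, so the $o_i$ span $E$ for an open dense set of $\theta$. For these $\theta$ the limit set of $\G_\theta$ spans $\R^{n,1}$.
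\end{proof}

\begin{lemma}\label{round}
Let $\tau$ be large in terms of $J$. Suppose that $w$ is round, that $w'$ is any non-trivial class, and that $|\nabla\ell_w-\nabla\ell_{w'}|\le1/10$ at some point of $U$. Then $w'$ or its inverse is round.
\end{lemma}

\begin{proof}
Let $\mu=\max_i|m_i(w')-1|$, so that $w'$ crosses at most $J(1+\mu)$ edges. Differentiate \eqref{length}, for $w$ and for $w'$, in the direction $H$ of the variable $\theta_i$. Bound the errors by Cauchy's estimate. By the choice of $\e_0$,
\[
\tfrac12|m_i(w')-1|\le\tfrac1{10}+O\big(e^{-\tau}J(2+\mu)\big)
\]
for every $i$. If $e^{-\tau}J$ is small this forces $\mu<1$, so $\mu=0$. A closed path that crosses each edge of a cycle exactly once goes once around it.
\end{proof}

\section{Orthogonality and coincidences among lengths}\label{sec5}

We now regard $J$ and $\tau$ as fixed and let $N\to\infty$. A round class $w=h_1g_1\cdots h_Jg_J$ is \emph{balanced} if $c(g_i)\asymp N$ for all $i$. Implied constants may depend on $J$, on $\tau$, and on the constants in this relation, but not on $N$.

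The \emph{shadow} of $w$ is the tuple $(\Pi g_i\Pi)_i$. At a base vertex it records $g_i$. At an arithmetic vertex, $\Pi g_i\Pi$ multiplies $e_0$ by $c(g_i)$ and fixes $e_1,\dots,e_q$. There the shadow records only the number $c(g_i)$.

\begin{proposition}\label{shadow}
If $w$ and $w'$ are balanced and have the same shadow, then on $U$
\[
|\ell_w-\ell_{w'}|+|\nabla\ell_w-\nabla\ell_{w'}|=O(N^{-5}).
\]
\end{proposition}

\begin{proof}
We work on $U_\C$. By Lemma \ref{products}(2), $w$ has the eigenvalue $e^{\ell_w}$, of modulus $\asymp N^J$. By \eqref{cartan}, $\|\wedge^2w\|\ll N^J$. So the other eigenvalues are $O(1)$, and
\[
\tr w=e^{\ell_w}+O(1).
\]

Put $B_i=h_ig_i$, so that $\|B_i\|\ll N$. Expand $\tr(B_1\cdots B_J)$ by inserting $I=\Pi+\sum_j\Pi_j$ after each factor. Since the $h_i$ commute with $\Pi$, the term in which every projection is $\Pi$ depends only on $\theta$ and the shadow.

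Any other term contains some $\Pi_j$. If $i\not\equiv j\pmod 6$, then $B_i$ fixes $V_j$ pointwise and preserves its complement, so $\Pi_jB_i=B_i\Pi_j=\Pi_j$. In the cyclic order, our $\Pi_j$ sits between two consecutive vertices of type $j$. Either the term vanishes, or $\Pi_j$ absorbs the five factors $B_i$ that separate those vertices. The term is therefore $O(N^{J-5})$.

It follows that $e^{\ell_w-\ell_{w'}}=1+O(N^{-5})$ on $U_\C$. The function $\ell_w-\ell_{w'}$ is continuous on this connected set and real on $U$, so it is $O(N^{-5})$ throughout. Cauchy's estimate bounds its gradient on $U$.
\end{proof}

\section{Recovering the shadow from the gradient}\label{sec6}

We next prove a converse to Proposition \ref{shadow}. Nothing is assumed about the letters or the length of the competing class $w'$.

\begin{proposition}\label{decode}
Let $\tau$ be large in terms of $J$, and fix $\theta\in U$. Suppose that $N$ is large, that $w$ is balanced, and that $w'$ is a non-trivial class with
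\[
\varrho:=|\nabla\ell_w(\theta)-\nabla\ell_{w'}(\theta)|\le N^{-2.1}.
\]
Then $w'$ or its inverse is round and has the same shadow as $w$.
\end{proposition}

Inversion does not change lengths. By Lemma \ref{round} we may therefore assume that $w'=h_1g_1'\cdots h_Jg_J'$.

\subsection{The gradient determines the projected axes}
This subsection applies to any round class $w$. Let
\[
w_i=g_ih_{i+1}g_{i+1}\cdots g_{i-1}h_i
\]
be the cyclic permutation that starts at $g_i$. Let $\xi_i^+$ and $\xi_i^-$ be its normalized attracting and repelling null vectors. Define a normalized null vector $\zeta_i$, a scalar $c_i>0$, and points $x_i,y_i,z_i$ of the closed unit ball of $\R^q$ by
\[
g_i\zeta_i=c_i\xi_i^+,\qquad \Pi\xi_i^+=e_0+x_i,\qquad\Pi\xi_i^-=e_0+y_i,\qquad\Pi\zeta_i=e_0+z_i .
\]
Since $g_i^{-1}w_ig_i=h_{i+1}w_{i+1}h_{i+1}^{-1}$,
\begin{equation}\label{recursion}
\zeta_i\ \text{ is the normalization of }\ h_{i+1}\xi_{i+1}^+ .
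\end{equation}
Lemma \ref{products}(3), applied to $g_i^{-1}w_ig_i$ and to $w_i^{-1}$, gives
\begin{equation}\label{near}
\zeta_i=\beta+O(e^{-\tau}),\qquad\xi_i^-=\alpha+O(e^{-\tau}).
\end{equation}
For large $\tau$, Lemma \ref{transverse} then shows that
\begin{equation}\label{ci}
c_i=-\langle g_i\zeta_i,e_0\rangle\asymp c(g_i),\qquad
1+x_i\cdot e_1=-c_i^{-1}\langle g_i\zeta_i,\alpha\rangle\asymp1 .
\end{equation}
The constants in \eqref{near} and \eqref{ci} do not depend on $\tau$. As $y_i=-e_1+O(e^{-\tau})$, we get $(x_i-y_i)\cdot e_1\gg1$. The oriented line from $y_i$ to $x_i$ has Pl\"ucker coordinates
\[
v_i=\frac{x_i-y_i}{|x_i-y_i|},\qquad \mu_i=x_i\wedge v_i .
\]
Since $v_i\cdot e_1\gg1$ and $z_i=e_2+O(e^{-\tau})$, for large $\tau$ we have
\begin{equation}\label{nondeg}
|x_i-y_i|\asymp1,\qquad|z_i\wedge v_i|\asymp1 .
\end{equation}
Primes will denote the same objects for $w'$. From here on constants may depend on $J$, $\tau$ and $\theta$.

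\begin{lemma}\label{lines}
We have $|v_i-v_i'|+|\mu_i-\mu_i'|\ll\varrho$ for every $i$.
\end{lemma}

\begin{proof}
The map $\theta_i\mapsto h_i$ is a local diffeomorphism to $\SO(E)_+$. So for each $Y\in\mathfrak{so}(E)$, the variation $h_i\exp(sY)$ corresponds to a tangent vector to $U$ that does not depend on the word. It replaces $w_i$ by $w_i\exp(sY)$. The left eigenvector of $w_i$ for $e^{\ell_w}$ is $\langle\cdot,\xi_i^-\rangle$, and hence
\[
\frac{d\ell_w}{ds}\Big|_{s=0}=\frac{\langle Y\xi_i^+,\xi_i^-\rangle}{\langle\xi_i^+,\xi_i^-\rangle}
=\frac{\langle Y\Pi\xi_i^+,\Pi\xi_i^-\rangle}{\langle\xi_i^+,\xi_i^-\rangle}.
\]
As $Y$ varies, $\langle Y\cdot,\cdot\rangle$ runs over all alternating forms on $E$. Thus the bivector
\[
\frac{\Pi\xi_i^+\wedge\Pi\xi_i^-}{\langle\xi_i^+,\xi_i^-\rangle}=s_i\,(e_0\wedge v_i+\mu_i),
\qquad s_i=\frac{|x_i-y_i|}{-\langle\xi_i^+,\xi_i^-\rangle},
\]
changes by $O(\varrho)$ when $w$ is replaced by $w'$. Its component in $e_0\wedge\R^q$ has norm $s_i$, so $|s_i-s_i'|\ll\varrho$. The lemma follows because $s_i\gg1$ and $|\mu_i'|\le1$.
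\end{proof}

\subsection{Base vertices}
\begin{lemma}\label{base}
If $i$ is a base vertex, then $g_i'=g_i$.
\end{lemma}

\begin{proof}
Work in the closed Klein ball of $\HH^q$. By proper discontinuity, $\beta$ has a closed half-space neighbourhood $\mathcal H$ whose $\Gb$-translates are pairwise disjoint and avoid a fixed neighbourhood of $\alpha$. Let $\mathcal H_0$ be a closed half-space neighbourhood of $\beta$ inside the interior of $\mathcal H$. These choices do not depend on $\tau$.

By \eqref{near}, for large $\tau$ we have $z_i\in\mathcal H_0$, and $y_i$ lies in no translate of $\mathcal H$. Since $g_i$ commutes with $\Pi$, we have $x_i\in g_i\mathcal H_0$. The ray from $y_i$ through $x_i$ cannot leave this half-space after entering it, so it ends at a boundary point $\hat x\in g_i\mathcal H_0$. In the same way $\hat x'\in g_i'\mathcal H_0$.

By \eqref{nondeg} both lines cut chords of length $\gg1$ from the ball. The endpoints of such chords are Lipschitz functions of the Pl\"ucker coordinates, so $|\hat x-\hat x'|\ll\varrho$. The boundary map $g_i^{-1}$ is $O(N)$-Lipschitz, and $N\varrho\to0$. Hence $g_i^{-1}\hat x'\in\mathcal H$ for large $N$. Thus $g_i\mathcal H$ meets $g_i'\mathcal H$, and $g_i=g_i'$.
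\end{proof}

\subsection{Arithmetic vertices}
\begin{lemma}\label{arithvertex}
If $i$ is an arithmetic vertex, then $c(g_i')=c(g_i)$.
\end{lemma}

\begin{proof}
At an arithmetic vertex $g_i$ fixes $e_1,\dots,e_q$. Therefore
\[
x_i=z_i/c_i,\qquad 1/c_i=|\mu_i|\,/\,|z_i\wedge v_i|,
\]
and likewise for $w'$. By \eqref{ci} and \eqref{nondeg}, $|\mu_i|\asymp1/N$. Since $\varrho=o(1/N)$, Lemma \ref{lines} gives $|\mu_i'|\asymp1/N$, and so $c(g_i')\asymp c_i'\asymp N$. Together with Lemma \ref{base}, this shows that $w'$ is balanced.

Let $\Theta=\max_i|z_i-z_i'|$, taken over all vertices. At an arithmetic vertex, the formula for $1/c_i$ and Lemma \ref{lines} give
\begin{equation}\label{recip}
|1/c_i-1/c_i'|\ll\varrho+\Theta/N,
\end{equation}
and hence $|x_i-x_i'|\ll\varrho+\Theta/N$. At a base vertex $g_i=g_i'$, so by \eqref{cartan}
\[
|x_i-x_i'|\le|(e_0+x_i)\wedge(e_0+x_i')|
\le\frac{\|\wedge^2g_i\|}{c_ic_i'}\,|(e_0+z_i)\wedge(e_0+z_i')|\ll\frac\Theta N .
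\]
Since $h_{i+1}$ commutes with $\Pi$, \eqref{recursion} says that $z_i$ is the image of $x_{i+1}$ under a fixed projective automorphism of the closed ball. This map is Lipschitz, so $\Theta\ll\varrho+\Theta/N$. For large $N$ we conclude that $\Theta\ll\varrho$. Now \eqref{recip} gives
\begin{equation}\label{cclose}
|c_i-c_i'|\ll N^2\varrho\le N^{-0.1}
\end{equation}
at every arithmetic vertex.

It remains to compare $c_i$ with $c(g_i)$. Let $i$ have type $j$. We have $c_i=-\langle\zeta_i,g_i^{-1}e_0\rangle$ and $g_i^{-1}e_0\in\R e_0\oplus V_j$, so
\[
|c_i-c(g_i)|\le c(g_i)\,|\Pi_j\zeta_i| .
\]
For $l=i+1,\dots,i+5$ we have $\Pi_jh_lg_l=\Pi_j$. By \eqref{recursion},
\[
|\Pi_j\zeta_{l-1}|\ll|\Pi_j\xi_l^+|=|\Pi_j\zeta_l|/c_l\ll|\Pi_j\zeta_l|/N .
\]
Thus $|\Pi_j\zeta_i|\ll N^{-5}$, and $c_i=c(g_i)+O(N^{-4})$. The same holds for $w'$. By \eqref{cclose}, $|c(g_i)-c(g_i')|<1/2$ for large $N$, and Lemma \ref{arith} forces equality.
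\end{proof}

Lemmas \ref{base} and \ref{arithvertex} prove Proposition \ref{decode}.

\section{Resonances, closed geodesics and matrix coefficients}

\subsection{Proof of the main theorems}
All three follow from one statement.

\begin{theorem}\label{general}
Let $p,q,k,\Gb$ and $\delta_*$ be as in Section \ref{sec4}, let $n=q+kp$, and let $\e>0$. There is a convex cocompact $\G'<\SO(n,1)_+$, Zariski dense if $k\ge1$, with $\delta_*\le\delta(\G')\le\delta_*+\e$ and
\[
\bar\sigma(\G')\ge\sigma_0-\e,\qquad\text{where}\quad
\sigma_0=\frac k6\Big(p-\frac32\Big)+\frac{6-k}6\cdot\frac{\db}2 .
\]
\end{theorem}

\begin{proof}
Choose $J$ with $5(n+1)/J\le\e$. Then choose $\tau$ large enough for Propositions \ref{family} and \ref{decode}. We check the hypotheses of Proposition \ref{criterion} at an arbitrary $\theta_0\in U$.

By \eqref{count} there is $C_0$ such that, for large $N$, each $\G_i$ has $\asymp N^{\delta(\G_i)}$ elements with $N/C_0\le c(g)\le N$. Let $\W$ be the set of round classes all of whose letters $g_i$ lie in this range. These classes are balanced, and (a) follows from \eqref{length}.

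If $w\in\W$ and $w'$ are as in (b), then by Proposition \ref{decode} the class $w'$ or its inverse has the same shadow as $w$. It then belongs to $\W$, and Proposition \ref{shadow} gives $\ell_w-\ell_{w'}=O(N^{-5})$.

For (c), let $M$ be the number of shadows of elements of $\W$. By Proposition \ref{shadow}, the gradients lie in $M$ balls of radius $O(N^{-5})$. A base vertex contributes a factor $\asymp N^{\db}$ to both $\#\W$ and $M$. An arithmetic vertex contributes $\asymp N^{p-1}$ to $\#\W$, but by Lemma \ref{arith} only $O(N)$ to $M$. Therefore $\#\W/\sqrt M\gg N^{\sigma_0J}$.

Proposition \ref{criterion} now gives $\bar\sigma(\G_\theta)\ge\sigma_0-\e$ outside a meagre set. By Baire's theorem and Proposition \ref{family}, some $\G'=\G_\theta$ has all the stated properties.
\end{proof}

In each of the following applications we take the $\e$ of Theorem \ref{general} small enough that $\sigma_0-\e>\max(\delta_*+\e-1,0)$. The lower bound for $\bar\sigma$ is then a lower bound for $\ess$.

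\begin{proof}[Proof of Theorem \ref{main1}]
Take $k=1$, $p=3$ and $q=n-3\ge3$. Let $\Gb<\SO(3,1)_+\subset\SO(q,1)_+$ be quasi-Fuchsian with $\db$ close to $2$. Then $\delta_*=2$, and $\sigma_0=\frac14+\frac5{12}\db$ is as close as we wish to $\frac{13}{12}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main2}]
Take $k=6$ and $q=n-6p\ge2$. There are no base vertices, so $\delta_*=p-1$ and $\sigma_0=\delta_*-\frac12$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main3}]
Take $k=0$, $q=2$, and $\Gb$ Fuchsian with $\db=\delta_0$. Then $\delta_*=\delta_0$ and $\sigma_0=\delta_0/2$.
\end{proof}

\subsection{Error terms}
\begin{proof}[Proof of Corollary \ref{coro}]
(1) Suppose that such an expansion holds. By partial summation, the series $\sum\ell_we^{-s\ell_w}$ over primitive classes continues meromorphically to $\Re s>\sigma$, with poles only in $F$. The non-primitive terms of $D(s)$ converge absolutely for $\Re s>\delta/2$. By \eqref{DZ}, $Z'/Z$ then has finitely many poles in $\Re s>\sigma$. Theorem \ref{zeta} gives $\ess(\G)\le\sigma$, a contradiction.

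(2) Let $R_s(t)$ be the kernel of the resolvent of $\HH^n$ at distance $t$. It is holomorphic in $\Re s>0$. Its classical hypergeometric formula gives, for $t\ge1$, a convergent expansion
\[
R_s(t)\sinh^{n-1}t=e^{(n-1-s)t}\sum_{l\ge0}r_l(s)e^{-2lt},
\]
with $r_l$ holomorphic in the same half-plane. Let $\phi,\psi\in C_c^\infty(X)$. For $\Re s>n-1$, unfolding and polar coordinates show that $\int_X\psi\,(\Delta-s(n-1-s))^{-1}\phi$ is a constant multiple of
\[
\int_0^\infty R_s(t)\,m_{\phi,\psi}(t)\sinh^{n-1}t\,dt .
\]
If $m_{\phi,\psi}$ has an expansion as in the statement, this integral continues meromorphically to $\Re s>\sigma$ with poles only in $F-2\Z_{\ge0}$. That set has finitely many points in the half-plane. If every pair $\phi,\psi$ had such an expansion, we would again have $\ess(\G)\le\sigma$.
\end{proof}

\end{document}
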